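\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[a4paper,nomarginpar]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The Hilbert Cube Shift and Induced Transformations]
      {A Characterization of the Hilbert Cube Shift\\
       and Induced Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37B05, 57N20; Secondary 37B40, 54B20, 54C55.}
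\keywords{Hilbert cube shift, topological conjugacy, absolute retracts,
          hyperspaces, dynamics.}

\begin{abstract}
Let $\Gamma$ be a countable group and let $Q$ be the Hilbert cube. We prove
that an action of $\Gamma$ on a compact metric space $X$ is topologically
conjugate to the shift on $Q^\Gamma$ if and only if it is an equivariant
absolute retract with a general position property, and that
$X\times Q^\Gamma$ is conjugate to $Q^\Gamma$ if and only if $X$ is an
equivariant absolute retract. These are dynamical versions of the theorems of
Toru\'nczyk and Edwards. As an application, for every homeomorphism of $X$ and
every closed invariant set $F$, we determine when the induced map on the
hyperspace of closed sets containing $F$ is conjugate to the shift on $Q^\Z$.
\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism $T$ of a compact metric space $X$ acts on the hyperspace
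$\cK(X)$ of nonempty closed sets and on the space $\cM(X)$ of Borel probability
measures. Starting with Bauer and Sigmund \cite{BS}, many authors have asked
how random these induced systems are. Glasner and Weiss \cite{GW} showed that
zero entropy passes from $X$ to $\cM(X)$, and Burguet and Shi \cite{BuS} that
positive entropy of $X$ forces infinite mean dimension of $\cM(X)$. Uniformly
positive entropy (UPE), Blanchard's topological counterpart of the
$K$-property \cite{Bl}, passes in both directions between $X$ and $\cK(X)$, by
Huang and Ye \cite{HY}, and between $X$ and $\cM(X)$, by Bernardes, Darji and
Vermersch \cite{BDV}.

In ergodic theory the step beyond the $K$-property is the Bernoulli property,
and Ornstein theory \cite{Or} tells us how to recognize it. Induced systems
very often live on a copy of the Hilbert cube $Q=[0,1]^\N$; this is so for
$\cK(X)$ whenever $X$ is a nondegenerate Peano continuum \cite{CS}. The natural
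Bernoulli model for them is the shift on $Q^\Z$, which contains every
invertible system. This leads to the problem of recognizing this shift up to
conjugacy.

Without dynamics, the problem is solved by two central theorems of
infinite-dimensional topology. Edwards proved that $X\times Q$ is homeomorphic
to $Q$ for every compact absolute retract $X$ (see \cite{Ch}), and Toru\'nczyk
\cite{To} characterized $Q$ among compact absolute retracts by a general
position property. West \cite{We} asked for equivariant versions for compact
Lie groups, and Ageev \cite{Ag} obtained a characterization theorem for compact
groups. Over finite alphabets, retracts of full shifts and the related extension
property were studied by Poirier and Salo \cite{PS} and by Meyerovitch
\cite{Me}. We know of no earlier version of either theorem for an infinite
discrete group. A basic obstacle is that the shift is transitive. It has no
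nonconstant invariant continuous functions, and no nontrivial automorphism
supported in a small open set.

In this paper we prove both theorems for every countable group $\Gamma$. Call a
system \emph{injective} if equivariant maps into it extend from subsystems. We
show that
\begin{itemize}
\item $X\times Q^\Gamma$ is conjugate to $Q^\Gamma$ if and only if $X$ is
injective. Thus every retract of the shift is a direct factor of it.
\item $X$ is conjugate to $Q^\Gamma$ if and only if it is injective and the
projection $X\times[0,1]^\Gamma\to X$ can be approximated by equivariant maps
which send the two faces $\{t(e)=0\}$ and $\{t(e)=1\}$ to disjoint sets.
\end{itemize}
This is Theorem~\ref{main}. We assume neither amenability nor freeness, and $X$
need not carry a convex or any other additional structure.

The criterion settles the Bernoulli problem for the hyperspaces $\cK_F(X)$ of
closed sets containing a closed invariant set $F$ (Theorem~\ref{hyper}). A
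nontrivial $\cK_F(X)$ is conjugate to $Q^\Z$ exactly when $F\ne\varnothing$,
the space $X\setminus F$ is locally connected, $T$ acts properly on it, and the
orbit space has no compact component. For instance, translation of the closed
subsets of $\R^n$ is conjugate to the Hilbert cube shift for every $n\ge2$, but
not for $n=1$. The full hyperspace $\cK(X)$ is never conjugate to it, even when
it is a Hilbert cube with UPE.

The proof follows the classical plan of first resolving and then shrinking (see
\cite{vM}), but it uses none of the classical theorems.
Lemmas~\ref{unknot} and~\ref{face} adapt Klee's trick and Anderson's twisting
of pairs of coordinates \cite{An}. Lemma~\ref{shrink} adapts the strategy of
Edwards and Toru\'nczyk of making a map one-to-one over $Z$-sets.
Lemma~\ref{loop} is a form of Mather's mapping torus trick \cite{Ma}, in the
spirit of Miller's resolution theorem \cite{Mi}. Two devices overcome
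transitivity. Lemma~\ref{face} reduces statements about a non-invariant face to
statements about an invariant set. In Lemma~\ref{improve}, real parameters are
replaced by slowly varying functions on $\Gamma$, chosen anew at each stage.

\section{Preliminaries}

Fix a countable group $\Gamma$ with identity $e$, and let $I=[0,1]$. A
\emph{system} is a nonempty compact metric space on which $\Gamma$ acts by
homeomorphisms. A \emph{morphism} is a continuous equivariant map. Embeddings,
conjugacies, automorphisms, retractions and homotopies are always morphisms.
Here products carry the diagonal action and the maximum metric, and real
parameters carry the trivial action. Morphisms are compared in the uniform
metric.

The \emph{Hilbert cube shift} is
$$
P:=Q^\Gamma=I^{\N\times\Gamma},\qquad (\gamma z)(k,\gamma'):=z(k,\gamma'\gamma).
$$
Its metric is $d(z,z'):=\sum_i\nu_i|z(i)-z'(i)|$, where the weights
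$\nu_i>0$ have sum $1$. We write $\zero,\one$ for the constant points and
$\pi:P^2\to P$ for the first projection. By redistributing the rows $k\in\N$
we get conjugacies $\sigma_n:P\to P^2$ which leave the rows $k\le n$ in place
in the first factor. Note that $\pi\sigma_n\to\id$ uniformly.

A system $X$ is \emph{injective} if every morphism into $X$ from a closed
invariant subset of a system $Y$ extends to a morphism $Y\to X$. Morphisms
$Y\to P$ correspond to arbitrary continuous maps $Y\to Q$. Hence $P$ is
injective, every system embeds in $P$, and the injective systems are the
retracts of $P$. Equivalently, $X$ is injective if and only if the space $X$ is
an absolute retract and some morphism $X^\Gamma\to X$ sends each orbit
$(\gamma x)_\gamma$ to $x$.

We say that $X$ has the \emph{disjoint faces property} if the projection
$X\times I^\Gamma\to X$ is a uniform limit of morphisms $u$ such that
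$$
u(x,t)\ne u(x',t')\quad\text{whenever } t(e)=0 \text{ and } t'(e)=1 .
$$
Every system of the form $X\times P$ has this property: overwrite a far row by
$t$.

When $X$ is injective, we regard it as a subsystem of $P$, fix a retraction
$r:P\to X$, and put
$$
[x,x']_\tau:=r\big((1-\tau)x+\tau x'\big)\qquad(\tau\in I).
$$
The symbol $\delta^*$ denotes a positive number which depends only on $\delta$
and $(X,r)$, and tends to $0$ with $\delta$. It may change from one occurrence
to the next.

A morphism $f:M\to X$ into an injective system is \emph{$\delta$-fine} if there
are a morphism $s:X\to M$ and a homotopy $h_\tau:M\to M$ with
$$
h_0=\id,\qquad h_1=sf,\qquad d(fs,\id)<\delta,\qquad
d(fh_\tau,f)<\delta\quad(\tau\in I).
$$
If we can take $fs=\id$, then $f$ is a \emph{$\delta$-retraction}. We call $f$
\emph{fine} if it is $\delta$-fine for all $\delta>0$. Fine morphisms are onto.
We shall use two simple facts about a $\delta$-fine $f$.
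\begin{itemize}
\item[(F1)] If $d(f,f')<\delta$, then $f'$ is $\delta^*$-fine: follow $h$ by
$s[f,f']_\tau$. In particular, the fine morphisms $P\to X$ form a complete
metric space $\cF$.
\item[(F2)] Points $y,y'\in M$ are joined by a \emph{standard path}, made of
$h_\tau y$, $s[fy,fy']_\tau$ and $h_{1-\tau}y'$. It depends continuously and
equivariantly on $(y,y')$. If $d(fy,fy')<\delta^*$, its image under $f$ has
diameter less than $\delta^*$.
\end{itemize}

Section~4, and only that section, uses the following classical results. Recall
that a Peano continuum is a connected, locally connected, compact metric space.

\medskip
\noindent{\bf Theorem 0.} {\it
{\rm(a)} A continuum cannot fail to be locally connected at exactly one point.
A Peano continuum is arcwise connected and locally arcwise connected, and its
points have arbitrarily small neighborhoods which are Peano continua \cite{Na}.

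{\rm(b)} Every Peano continuum has a compatible geodesic metric \cite{Bi,Mo}.

{\rm(c)} The hyperspace of a Peano continuum is an absolute retract \cite{Wo}.}

\section{Proof of the Main Result}

In Lemmas~\ref{embed}--\ref{improve}, $X$ is an injective system.

\begin{lemma}\label{embed}
If $X$ has the disjoint faces property, then for every system $Y$ the
embeddings are residual among the morphisms $Y\to X$.
\end{lemma}

\begin{proof}
Let $A,B\subset Y$ be disjoint closed sets, and let $\varphi:Y\to I$ be
continuous, equal to $0$ on $A$ and to $1$ on $B$. The morphisms $g$ with
$g(A)\cap g(B)=\varnothing$ form an open set. It is dense, since any $g$ is
approximated by $y\mapsto u\big(gy,(\varphi(\gamma y))_\gamma\big)$ with $u$ as
in the definition. Countably many pairs $(A,B)$ separate the points of $Y$.
\end{proof}

\begin{lemma}\label{push}
Let $q:P\to X$ be a morphism and $c:Y\times I\to P$ a homotopy with
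$\diam qc(\{y\}\times I)<\eps$ for all $y$. Then there are homeomorphisms
$\Psi_y^\tau$ of $P^2$, forming a morphism $Y\times I\times P^2\to P^2$, which
fix $P\times\{\zero\}$ pointwise and satisfy
$$
\Psi_y^0=\id,\qquad \Psi_y^1\big(c(y,0),\one\big)=\big(c(y,1),\one\big),\qquad
d(q\pi\Psi_y^\tau,q\pi)<2\eps .
$$
\end{lemma}

\begin{proof}
Choose a finite set $E=\{1,\dots,n\}\times F$ and $a\in(0,1/4)$ such that
$d(qz,qz')<\eps/10$ whenever $|z-z'|\le2a$ on $E$. Take a homeomorphism of
$I^2$ which fixes $I\times\{0\}$ pointwise, changes the first coordinate by at
most $2a$, and maps $I\times\{1\}$ into $[a,1-a]\times\{1\}$. (Slide the two
upper corners along the boundary.) Applied in each coordinate, it gives an
automorphism $\beta$ of $P^2$. Write $\beta(c,\one)=(c',\one)$.

Approximate $c'$ by a piecewise linear homotopy and subdivide. This gives
morphisms $c_0,\dots,c_N:Y\to[a,1-a]^{\N\times\Gamma}$ such that
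$c_0=c'(\cdot,0)$, $c_N=c'(\cdot,1)$, $\|c_{l+1}-c_l\|_\infty\le a/4$, and each
$c_l(y)$ is within $2a$ on $E$ of a point of $c'(\{y\}\times I)$. For a bounded
function $v$ on $\N\times\Gamma$, let $\hat v(k,\gamma)$ be the maximum of
$|v|$ on the finite set
$\{(k,\gamma)\}\cup(\{1,\dots,n\}\times FF^{-1}\gamma)$, and let
$\chi(v):=\max(0,1-2\hat v/a)$. With coordinatewise products, and suppressing
$y$, define
$$
\Lambda_l^\tau(z,p):=\big(z+\tau\,p\,\chi(z-c_l)\,(c_{l+1}-c_l),\ p\big).
$$
For fixed $p$ this is the identity plus a contraction of
$\ell^\infty(\N\times\Gamma)$, hence a bijection of that space. A coordinate of
$z$ moves only if it is within $a/2$ of the corresponding coordinate of $c_l$,
and then it lies in $(0,1)$ before and after the move. So $\Lambda_l^\tau$ is a
continuous bijection of $P^2$, and therefore a homeomorphism. Moreover,
$\Lambda_l^1(c_l,\one)=(c_{l+1},\one)$. Let $\Lambda^\tau$ be the isotopy
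obtained by performing these $N$ isotopies in succession, and put
$\Psi^\tau:=\beta^{-1}\Lambda^\tau\beta$.

Only the estimate remains. If a coordinate in $E$ moves during step $l$, then
the moving point is within $a$ of $c_l$ on all of $E$ throughout that step.
Looking at the first and last such steps, we see that $\Lambda^\tau$ changes
$q\pi$ by less than $\eps+6\eps/10$. If there is no such step, the change is
less than $\eps/10$. Each of $\beta^{\pm1}$ adds less than $\eps/10$.
\end{proof}

\begin{lemma}\label{unknot}
Let $q:P\to X$ be fine and let $\iota:P\to P$ be a morphism with
$d(q\iota,q)<\delta$. There is an automorphism $\Phi$ of $P^2$, fixing
$P\times\{\zero\}$ pointwise, such that $d(q\pi\Phi,q\pi)<\delta^*$ and
$\pi\Phi(z,\one)=\iota z$. If $\iota$ is an embedding, we can have
$\Phi(z,\one)=(\iota z,\one)$. The same holds with $\zero$ and $\one$
interchanged.
\end{lemma}

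\begin{proof}
Split the second factor, so that points are triples $(z,j,p)$. Let $\Psi_y$ be
the time-one map given by Lemma~\ref{push} for the standard path from $y$ to
$\iota y$. Let $\Psi'_y$ be the one for the segment from $\one$ to $y$, with no
estimate required. First apply $\Psi'_z$ to $(j,p)$. Then apply $\Psi_j$ to
$(z,p)$, using the new value of $j$. This sends $(z,\one,\one)$ to
$(z,z,\one)$, and then to $(\iota z,z,\one)$. If $\iota$ is an embedding,
extend $\iota^{-1}$ to a morphism $\iota':P\to P$ and finish by applying
$(\Psi'_{\iota'z})^{-1}$ to $(j,p)$. For the last assertion, conjugate by the
reflection $j\mapsto\one-j$ of the whole second factor.
\end{proof}

Let $A_n:=\{z\in P: z(k,e)=0\text{ for some }k\le n\}$. These sets are not
invariant.

\begin{lemma}\label{face}
Let $n\in\N$, $a\in(0,1)$, and let $V$ be a neighborhood of $\one$ or of
$\zero$ in $P$. There is an automorphism $S$ of $P^2$, fixing
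$\{\one\}\times P$ pointwise, such that $d(\pi S,\pi)\le a$ and
$S(A_n\times P)\subset P\times V$.
\end{lemma}

\begin{proof}
By symmetry we may assume $V\supset\{j:j\ge b\text{ on }E\}$, with $E$ finite
and $0<b<1$. List the triples $(k,k',\gamma')$ with $k\le n$ and
$(k',\gamma')\in E$, say $N$ of them, and fix $1>b_1>\dots>b_{N+1}=b$. Let
$\beta_l$ be a homeomorphism of $I^2$ which is the identity outside
$[0,a)\times[0,b_l)$ and maps $\{0\}\times I$ into $\{0\}\times[b_{l+1},1]$.
For $l=1,\dots,N$ in turn, with $(k,k',\gamma')$ the $l$-th triple, apply
$\beta_l$ to all the pairs of coordinates
$$
\big(z(k,\gamma),\,j(k',\gamma'\gamma)\big)\qquad(\gamma\in\Gamma).
$$
These pairs are disjoint, so each operation is an automorphism. Let $S$ be
their composition. Coordinates of $z$ move only within $[0,a)$, and those equal
to $0$ remain so. If $z(k,e)=0$, then $j(k',\gamma')\ge b_{l+1}$ after the
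$l$-th operation, and no later operation changes this coordinate.
\end{proof}

A closed invariant set $Z\subset X$ is a \emph{$Z$-set} if $\id_X$ is a uniform
limit of morphisms whose images miss $Z$.

\begin{lemma}\label{avoid}
Let $q:P\to X$ be fine, $Z\subset X$ a $Z$-set and $\eta>0$. There is an
automorphism $\Theta$ of $P^2$, fixing $P\times\{\one\}$ pointwise, such that
$d(q\pi\Theta,q\pi)<\eta$ and
$$
q\pi\Theta(z,j)\in Z\ \Longrightarrow\ d(j,\one)<\eta .
$$
\end{lemma}

\begin{proof}
Choose $n$ and $b\in(0,1)$ such that $d(j,\one)<\eta$ whenever $j\ge b$ on the
first $n$ rows, and write $\sigma_nj=(j',j'')$. Take a morphism
$v:X\to X\setminus Z$ close to the identity. Then take $s:X\to P$ with $qs$ so
close to the identity that $qsv(X)$ misses $Z$. Lemma~\ref{unknot}, with
$\iota=svq$, gives an automorphism $\Phi$ in the variables $(z,j'')$ which
changes $q(z)$ by less than $\eta$, is the identity for $j''=\one$, and has
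$q\pi\Phi\notin Z$ for $j''=\zero$. The last property persists for $j''$ in a
neighborhood $V$ of $\zero$.

Let $S$ be given by Lemma~\ref{face} in the variables $(j',j'')$. Then
$q\pi\Phi S\notin Z$ when $j'\in A_n$. By compactness there is $c\in(0,1)$ such
that this remains true when $j'(k,e)\le c$ for some $k\le n$. Since $Z$ is
invariant, it is also true when $j'(k,\gamma)\le c$ for some $k\le n$ and some
$\gamma$. To obtain $\Theta$, first apply to each coordinate of $j'$ an
increasing homeomorphism of $I$ taking $b$ to $c$, and then apply $\Phi S$.
\end{proof}

\begin{lemma}\label{shrink}
If $X$ has the disjoint faces property, then every fine morphism $P\to X$ is a
uniform limit of conjugacies.
\end{lemma}

\begin{proof}
We show in three steps that a generic $q\in\cF$ is one-to-one. Each step
concerns countably many conditions of the form
$$
qz=qz' \text{ and } (z,qz)\text{ lies in a given closed set}
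\ \Longrightarrow\ d(z,z')<\eps .
$$
Such conditions are open, so only their density has to be checked. It suffices
to approximate $q\pi$ by fine morphisms on $P^2$ for which the corresponding
pairs of points have arbitrarily close first coordinates. We can then compose
with $\sigma_m$ for large $m$.

Given $q\in\cF$ and $\eps>0$, Lemma~\ref{unknot} with $\iota=sq$ gives an
automorphism $\Phi_0$ such that $d(q\pi\Phi_0,q\pi)<\eps$ and
$\pi\Phi_0(z,\one)$ depends only on $qz$. By compactness there is
$\eta\in(0,\eps)$ such that $\pi\Phi_0(z,j)$ and $\pi\Phi_0(z',j')$ are
$\eps$-close in each of the following cases:
\begin{itemize}
\item[(a)] $(z,j)$ and $(z',j')$ are $\eta$-close;
\item[(b)] $j$ and $j'$ are $\eta$-close to $\one$, and $d(qz,qz')<\eta$.
\end{itemize}

\smallskip
\noindent\emph{Step 1. For a given $Z$-set $Z$, a generic $q$ has one-point
fibers over $Z$.}
Take $\Theta$ from Lemma~\ref{avoid}, with $\eta/2$ in place of $\eta$. Two
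points in a fiber of $q\pi\Theta$ over $Z$ satisfy (b). Hence
$q\pi\Theta\Phi_0^{-1}$, which is $2\eps$-close to $q\pi$, is as required.

\smallskip
\noindent\emph{Step 2. For a generic $q$, if $qz=qz'$ and some coordinate of
$z$ vanishes, then $z=z'$.}
By equivariance it is enough to treat $z\in A_n$ for a fixed $n$.
Lemma~\ref{embed}, applied to the disjoint union of $P$ and $X$, shows that the
morphisms $g:P\to X$ whose image is missed by some morphism $1/k$-close to
$\id_X$ form a dense open set, for each $k$. So there is an embedding $g$, as
close to $q$ as we wish, such that $Z:=g(P)$ is a $Z$-set. By Step~1 we may
perturb $q$ so that it has one-point fibers over $Z$. Then $\iota:=q^{-1}g$ is
an embedding, and $q\iota$ is close to $q$. By Lemma~\ref{unknot} we may assume
that there is an automorphism $\Phi$ with $\Phi(z,\one)=(\iota z,\one)$ and
$d(q\pi\Phi,q\pi)<\eps$.

Take $\Theta$ from Lemma~\ref{avoid} with a constant $\eta'<\eps$, and put
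$q':=q\pi\Theta\Phi$. Then $q'(z,\one)=gz$. Suppose $q'(z',j')=gz$, and write
$\Phi(z',j')=(y,j)$. We have $d(j,\one)<\eta'$ and $d(qy,gz)<\eta'$. Since
$q^{-1}(gz)=\{\iota z\}$, compactness shows that the distance from $(y,j)$ to
$\Phi(z,\one)$ tends to $0$ with $\eta'$, uniformly. So $d(z,z')<\eps$ if
$\eta'$ is small. By compactness again, there is a neighborhood $V$ of $\one$
such that $q'(z,j)=q'(z',j')$ and $j\in V$ imply $d(z,z')<\eps$. Take $S$ from
Lemma~\ref{face} with $a\le\eps$ small. Then $q'S$ is $3\eps$-close to $q\pi$,
and $q'S(z,j)=q'S(z',j')$ with $z\in A_n$ implies $d(z,z')<3\eps$.

\smallskip
\noindent\emph{Step 3. A generic $q$ is one-to-one.}
Let $\Phi_0$ and $\eta$ be associated with $q$ and $\eps$ as above. By Step~2,
applied on $P^2$, there is a fine $q'$ with $d(q',q\pi)<\eta/2$ such that every
point with a vanishing coordinate is alone in its fiber. Choose $N>4/\eta$ and
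a finite set $E$ with $\sum_{i\notin E}\nu_i<\eta/2$. By compactness we can
successively choose $1=c_0>c_1>\dots>c_{N-1}>0$ so that, for $0\le l\le N-2$
and $i\in E$,
$$
q'(z,j)=q'(z',j'),\ \ j(i)\le c_{l+1}
\quad\Longrightarrow\quad d(z,z')<\eta,\ \ j'(i)<c_l .
$$
Let $\theta$ be an increasing homeomorphism of $I$ with $\theta(c_l)=1-l/N$,
acting coordinatewise on $P$. Suppose $q'(z,j)=q'(z',j')$. Then
$d(qz,qz')<\eta$. Also $|\theta j-\theta j'|\le2/N$ on $E$, so
$d(\theta j,\theta j')<\eta$. If $j$ or $j'$ has a coordinate in $E$ which is
at most $c_1$, then $(z,\theta j)$ and $(z',\theta j')$ satisfy (a). Otherwise
they satisfy (b). Hence $q'(\id\times\theta)^{-1}\Phi_0^{-1}$, which is
$2\eps$-close to $q\pi$, is as required.
\end{proof}

It remains to construct a fine morphism $P\to X$. For $y,w\in I$ and
$\kappa\ge0$, let $m_\kappa(y,w)$ be the point of $[y-\kappa,y+\kappa]$ nearest
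to $w$. We use the same notation coordinatewise on $P$. Thus $m_0(y,w)=y$, and
$m_\kappa(y,w)=w$ for $\kappa\ge1$. The value $m_\kappa(y,w)$ does not change
when $w$ moves linearly to it.

\begin{lemma}\label{loop}
Let $f:P\to X$ be a $\delta$-retraction, $\Omega:=P^3$ and $f_1(z,j,p):=fz$.
There are a continuous function $\theta:I\to[0,6]$ with
$\theta(0)=\theta(1)=0$, and continuous families of morphisms
$$
g_t:\Omega\to X,\qquad i_t:X\to\Omega,\qquad D_t^\tau:\Omega\to\Omega
\qquad(t\in\R,\ \tau\in I),
$$
of period $3$ in $t$, such that $d(g_t,f_1)<4\delta$, $g_ti_t=\id$, and
$$
D_t^0=\id,\qquad D_t^1=i_tg_t,\qquad g_{t+\theta(\tau)}D_t^\tau=g_t,\qquad
D_t^\tau i_t=i_{t+\theta(\tau)} .
$$
\end{lemma}

\begin{proof}
Let $s,h$ be associated with $f$, and let $\Psi$ be given by Lemma~\ref{push}
for the homotopy $h$. Let $B^\tau$ be the automorphism of $\Omega$ which applies
$\Psi_j^\tau$ to $(z,p)$. Then $B^0=\id$, $d(f_1B^\tau,f_1)<4\delta$ and
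$B^1(z,z,\one)=(sfz,z,\one)$. Put
$\rho_\kappa(z,j,p):=(z,m_\kappa(z,j),m_\kappa(\one,p))$, and define,
periodically in $t$,
$$
\begin{array}{c|ccc}
 &0\le t\le1&1\le t\le2&2\le t\le3\\ \hline
\kappa(t)&1-t&t-1&1\\
g_t&f_1&f_1B^1\rho_{t-1}&f_1B^{3-t}
\end{array}
$$
The definitions agree at $t=1$ because $fsf=f$. The segment from $\omega$ to
$\rho_{\kappa(t)}\omega$ lies in one fiber of $g_t$.

On the set $\{(\omega,t):\rho_{\kappa(t)}\omega=\omega\}$ consider the following
continuous semiflow, in which $t$ increases at unit speed. From time $t$ to
time $t'\ge t$, the point $\omega$ goes to $\rho_{\kappa(t')}\omega$ within
$[0,1]$, stays fixed within $[1,2]$, and goes to
$(B^{3-t'})^{-1}B^{3-t}\omega$ within $[2,3]$. The value $x=g_t\omega$ is
constant along trajectories. At the first time congruent to $1$ modulo $3$, a
trajectory is at a point $(z,z,\one)$ with $fz=x$. Three units later it is at
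$(sx,sx,\one)$, and from then on it has period $3$. Let $i_t(x)$ be this
periodic trajectory.

Now $D_t^\tau\omega$ first follows the above segment, then follows the semiflow
for six units of time, reaching $i_{t+6}(x)$, and finally returns along
$i_{t'}(x)$ as $t'$ decreases to $t$. The function $\theta$ records the change
in $t$.
\end{proof}

The next lemma is the heart of the proof. A $\delta$-retraction can be made
arbitrarily fine by a perturbation whose size depends only on $\delta$.

\begin{lemma}\label{improve}
For every $\delta$-retraction $f:P\to X$ and every $\delta'>0$ there is a
$\delta'$-retraction $f':P\to X$ with $d(f,f')<\delta^*$.
\end{lemma}

\begin{proof}
The projection $P^3\to P$ is a uniform limit of conjugacies. So we may replace
$f$ by a nearby copy of $f_1$, and assume that the conclusion of
Lemma~\ref{loop} holds with $\Omega=P$ and $f_1=f$. Let $s,h$ be associated with
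$f$. Let $x_0:=r(\zero)$, a fixed point, and let $R\ge10$ be a constant to be
chosen later. For $a\in\R$ define
$$
C(x,a):=\begin{cases}x,&a\le2R,\\ [x,x_0]_{a/R-2},&2R\le a\le3R,\\
x_0,&a\ge3R,\end{cases}
\qquad
H(z,a):=\begin{cases}z,&a\le R,\\ h_{a/R-1}z,&R\le a\le2R,\\
sC(fz,a),&a\ge2R.\end{cases}
$$
Then
\begin{equation}\label{HC}
d\big(fH(z,a),C(fz,a)\big)<\delta .
\end{equation}
Put $t_*:=-3R-1$ and $\Sigma:=[0,3R]\times[t_*,3R]$. For a pair $(u,t)$ write
$$
a:=\max(u,t),\quad \kappa_1:=\max(0,1-u),\quad \kappa_2:=\max(0,-u-t),\quad
\kappa:=\kappa_1+\kappa_2 .
$$
We shall construct, on a copy of $P$, a fine morphism $J$ onto $P$ and a
$\delta'$-retraction $G$ onto $X$ which is close to $fJ$.

\smallskip
\noindent\emph{Step 1. The morphism $J$.}
Fix a symmetric subadditive length function $|\cdot|$ on $\Gamma$ with finite
balls. For $\lambda>0$ let
$$
L_\lambda:=\big\{\sigma\in\Sigma^\Gamma:
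\|\sigma(\gamma'\gamma)-\sigma(\gamma)\|_\infty\le\lambda|\gamma'|
\text{ for all }\gamma,\gamma'\big\}.
$$
As $\lambda\to0$, these systems decrease to the set of constant functions,
which we identify with $\Sigma$. Any $1$-Lipschitz self-map of $\Sigma$, applied
at each site $\gamma$, preserves $L_\lambda$. The componentwise formula
$\tilde\sigma(\gamma):=\max_{\gamma'}(\sigma(\gamma'\gamma)-\lambda|\gamma'|)$
defines a retraction $\Sigma^\Gamma\to L_\lambda$ which is constant on the
segment from $\sigma$ to $\tilde\sigma$. Let
$\ell:P^4\times\Sigma^\Gamma\to P^4\times L_\lambda$ be the resulting
retraction. Its domain is conjugate to $P$. Precomposition with $\ell$ preserves
fine morphisms and $\delta'$-retractions.

For $(z,w_1,w_2,p,u,t)\in P^4\times\Sigma^\Gamma$ put
$$
z_*:=m_{\kappa_1}(z,w_1),\qquad J:=m_{\kappa_2}\big(H(z_*,a),w_2\big).
$$
Here the coordinate $(k,\gamma)$ of each expression is computed with the values
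of $\kappa_1,\kappa_2,a$ at $\gamma$. The following moves, performed in order,
preserve $J$ and $P^4\times L_\lambda$.
\begin{itemize}
\item Move $w_2$ linearly to $J$, then $w_1$ to $z_*$, then $z$ to $z_*$, and
$p$ to $\one$.
\item Replace $u$ by $\max(u,\tau t)$, $\tau\in I$. This changes neither $a$ nor
$\kappa_2$. It does not change $z_*$, since now $z=w_1$.
\item Move $t$ linearly to $t_*$. Here $a=u$ is constant and $\kappa_2$ does not
decrease.
\item Now $\kappa_2\ge1$ everywhere, so $J=w_2$. Move $u$ linearly to $0$, and
$z,w_1$ to $w_2$.
\end{itemize}
This deformation ends at the section $y\mapsto(y,y,y,\one,0,t_*)$ of $J$. So
$J\ell$ is fine, for every $\lambda$.

\smallskip
\noindent\emph{Step 2. The morphism $G$ for constant parameters.}
In this step and the next, $u\in[0,3R]$ and $t\ge t_*$ are real numbers. Given
$(z,u,t)$, put
$$
\xi:=g_tz,\qquad y:=H(z,u).
$$
By \eqref{HC} and Lemma~\ref{loop}, the points $y$ and $i_tC(\xi,u)$ have
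$\delta^*$-close images under $f$. Lemma~\ref{push}, applied to the standard
path between them, gives homeomorphisms $\Psi=\Psi_{z,u,t}$ of $P^2$ with
$$
\Psi(y,\one)=\big(i_tC(\xi,u),\one\big),\qquad d(f\pi\Psi,f\pi)<\delta^* .
$$
We choose $\Psi$ as a function of $(z,u/R,t\bmod3)$, independently of $R$.

Let $W$ be the set of all $(z,v,p,u,t)$ with $z,v,p\in P$,
$\|v-y\|_\infty\le\kappa$ and $\|p-\one\|_\infty\le\kappa$. On $W$ put
$\zeta:=g_t\pi\Psi(v,p)$. Call a point \emph{tight} if $(v,p)=(y,\one)$. All
points with $\kappa=0$ are tight, and $\zeta=C(\xi,u)$ at tight points. Define
\begin{equation}\label{defG}
G:=\begin{cases}C(\zeta,t)&\text{if }\min(u,t)\le R,\\
C(\xi,a)&\text{at tight points.}\end{cases}
\end{equation}
The two closed sets cover $W$, and the formulas agree on their intersection. So
$G$ is continuous and equivariant. We extend $G$ to points
$(z,w_1,w_2,p,u,t)$ by means of the map to $W$ which sets
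$$
v:=m_{\kappa_2}\big(m_{\kappa_1}(y,w_1),w_2\big)
$$
and replaces $p$ by $m_\kappa(\one,p)$. If $W$ is embedded by $w_1=w_2=v$, this
map is a retraction. It is homotopic to the identity within its fibers: move
$w_2$ linearly to $v$, then $w_1$ to $v$, then $p$ to $m_\kappa(\one,p)$. During
the second move, each coordinate of $m_{\kappa_1}(y,w_1)$ varies monotonically
between two values within $\kappa_2$ of the corresponding coordinate of $v$, so
$v$ is unchanged.

We claim that
\begin{equation}\label{close}
d(G,fJ)<\delta^*\quad\text{on }P^4\times\Sigma,
\end{equation}
with a bound independent of $R$. If $\kappa=0$, then $J=H(z,a)$ and
$G=C(\xi,a)$, so the claim follows from \eqref{HC}. If $\kappa>0$, then $u<1$ or
$t<0$, so $G=C(\zeta,t)$, and $\zeta$ is $\delta^*$-close to $fv$. By \eqref{HC}
it suffices to check that $J=H(v,t)$. If $u\ge1$, then $\kappa_1=0$, $t<0$ and
$a=u$, so $J=v$. If $u<1$ and $t\le R$, then $y=z$ and $a\le R$, so again $J=v$.
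If $u<1$ and $t>R$, then $\kappa_2=0$, $v=z_*$ and $a=t$. This proves the claim.

\smallskip
\noindent\emph{Step 3. Deforming $W$ to a section of $G$.}
We perform six moves, each with parameter $\tau\in I$.

(1) Replace $u$ by $u_\tau:=\max(0,u-7\tau)$ and $v$ by
$m_\kappa(H(z,u_\tau),v)$, where $\kappa$ has its initial value. We remain in
$W$, because $\kappa$ is nonincreasing as a function of $u$. Points which start
with $\kappa=0$ stay tight. The others keep $\min(u,t)\le R$. Since $u/R$
changes by at most $7/R$, uniform continuity and \eqref{defG} show that the
change in $G$ tends to $0$, uniformly, as $R\to\infty$. After this move every
point is tight or satisfies
\begin{equation}\label{free}
u=0\quad\text{or}\quad u+t\le-7 .
\end{equation}

(2) Write $\Psi(v,p)=(w,p')$. Replace $t$ by $t+\theta(\tau)$ and $z$ by
$D_t^\tau z$. Replace $(v,p)$ by the preimage of
$$
\big(D_t^\tau w,\ (1-\tau)p'+\tau\one\big)
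$$
under the homeomorphism $\Psi$ attached to the new values of $(z,u,t)$. By
Lemma~\ref{loop}, $\xi$ and $\zeta$ do not change, and tight points stay tight.
Points satisfying \eqref{free} have $\kappa\ge1$ throughout. So we remain in
$W$. By \eqref{defG}, the change in $G$ again tends to $0$ as $R\to\infty$.

At the end of this move $t$ has its former value, $z=i_t\xi$, and
$\Psi(v,p)=(i_t\zeta,\one)$. From now on we describe such points by the
quadruples $(\xi,\zeta,u,t)$. A quadruple represents a point of $W$ whenever
$\kappa\ge1$, and it represents a tight point exactly when $\zeta=C(\xi,u)$. The
remaining moves preserve $G$.

(3) Replace $\xi$ by $[\xi,\zeta]_{\tau\kappa_1}$. Tight points do not move,
since for them $\kappa_1>0$ implies $\xi=\zeta$. The others have $\kappa\ge1$
and $G=C(\zeta,t)$. Afterwards all points with $u=0$ are tight, so every
non-tight point has $u+t\le-7$.

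(4) For $t\ge0$, replace $u$ by $\max(u,\tau t)$, keeping $\xi$ fixed and
$\zeta=C(\xi,u)$. For $t\le0$ do nothing. The points that move are tight, and
$a$ is constant. Afterwards $t\le u$, and $G=\zeta$ at every point.

(5) Move $t$ linearly to $t_*$, keeping $\xi,\zeta,u$ fixed.

(6) Now $\kappa\ge1$ everywhere. Move $u$ linearly to $0$ and replace $\xi$ by
$[\xi,\zeta]_\tau$.

We arrive at $s'(\zeta)$, where $s'(x):=(x,x,0,t_*)$ satisfies $Gs'=\id$. Precede
these moves by the deformation onto $W$, and follow them by $s'[\zeta,G_0]_\tau$,
where $G_0$ is the initial value of $G$. Move (2) may take $t$ beyond $3R$. Since
$G=x_0$ whenever $t\ge3R$, we may replace $t$ by $\min(t,3R)$ in the resulting
homotopy, leaving its $P^4$-component as it is.

For $R$ large, we have obtained a homotopy of $P^4\times\Sigma$ from the identity
to $s'G$ which changes $G$ by less than $\delta'$. Fix such an $R$. By
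inspection of the moves, the $\Sigma$-component of this homotopy depends only on
$(u,t)$ and $\tau$, and it is $1$-Lipschitz in $(u,t)$ for each $\tau$.

\smallskip
\noindent\emph{Step 4. Slowly varying parameters.}
Since $X$ is injective, $G$ extends to a morphism
$P^4\times\Sigma^\Gamma\to X$. Since $P^4$ is injective, the $P^4$-component of
the homotopy extends to $P^4\times\Sigma^\Gamma\times I$, with the values
prescribed by $\id$ at $\tau=0$ and by $s'G$ at $\tau=1$. Extend the
$\Sigma$-component by applying it at each site. The resulting homotopy from $\id$
to $s'G$ preserves every $P^4\times L_\lambda$.

By compactness, for small $\lambda$ it changes $G$ by less than $\delta'$ on
$P^4\times L_\lambda$, and \eqref{close} holds on that set. Thus $G\ell$ is a
$\delta'$-retraction and $d(G\ell,fJ\ell)<\delta^*$. By Step~1 and
Lemma~\ref{shrink}, with target $P$, there is a conjugacy
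$\varphi:P^4\times\Sigma^\Gamma\to P$ with $d(f\varphi,fJ\ell)<\delta$. Take
$f':=G\ell\varphi^{-1}$.
\end{proof}

\begin{theorem}\label{main}
Let $\Gamma$ be a countable group acting by homeomorphisms on a nonempty compact
metric space $X$.
\begin{itemize}
\item[\rm(a)] $X$ is conjugate to $Q^\Gamma$ if and only if it is injective and
has the disjoint faces property.
\item[\rm(b)] $X\times Q^\Gamma$ is conjugate to $Q^\Gamma$ if and only if $X$ is
injective.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Both properties hold for $P$ and are invariant under conjugacy. Conversely,
let $X$ be injective. The retraction $r$ is a $\delta_0$-retraction for any
$\delta_0>\diam X$. Choose $\delta_n\to0$ so that the corresponding bounds
$\delta_n^*$ in Lemma~\ref{improve} are summable. Starting from $f_0=r$, that
lemma gives $\delta_n$-retractions $f_n$ with $d(f_n,f_{n+1})<\delta_n^*$. They
converge uniformly, and the limit is fine by (F1). If $X$ also has the disjoint
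faces property, Lemma~\ref{shrink} gives a conjugacy $P\to X$.

(b) If $X$ is injective, then $X\times P$ satisfies both conditions in (a).
Conversely, $X\times\{\zero\}$ is a retract of $X\times P$.
\end{proof}

For the trivial group, the disjoint faces property asks for two maps close to the
identity with disjoint images, which is Toru\'nczyk's condition. Its literal
equivariant version is too weak for $\Gamma=\Z$. Indeed,
$$
X_0:=\{t\in I^\Z: t_n\le\max(t_{n-1},t_{n+1})\text{ for all }n\}
$$
is a retract of $I^\Z$, by $t_n\mapsto\min(t_n,\max(t_{n-1},t_{n+1}))$. So
$X_0^\N$ is injective. Overwriting a far factor by the constant $0$ or $1$ gives
morphisms close to the identity with disjoint images. Yet $X_0^\N$ has no point
of least period $2$, so it is not conjugate to $Q^\Z$.

\section{Induced Transformations on Hyperspaces}

In this section $\Gamma$ is infinite and torsion-free. For a system $X$ and a
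closed invariant set $F\subset X$, possibly empty, let
$$
\cK_F(X):=\{K\in\cK(X):K\supset F\},
$$
with the Hausdorff metric and the induced action. An action on a locally compact
space is \emph{proper} if each compact set meets only finitely many of its
translates.

Given distinct elements $\gamma_n\in\Gamma$, we say that a sequence $(K_n)$ in
$\cK_F(X)$ has \emph{type} $(K,K')$ if $K_n\to K$ and $\gamma_nK_n\to K'$.

\begin{lemma}\label{cross}
Suppose $\cK_F(X)$ is injective. Then sequences of every type exist. Moreover,
let $(K_n)$ and $(L_n)$ have the same type $(K,K')$, and let $U,V\subset X$ be
open sets with $K\cap\partial U=K'\cap\partial V=\varnothing$. Then, for large
$n$, $K_n$ meets $U\cap\gamma_n^{-1}V$ if and only if $L_n$ does.
\end{lemma}

\begin{proof}
Regard $\cK_F(X)$ as a retract of $P$. Choose finite sets $E_n$ exhausting
$\Gamma$ so slowly that $E_n\cap E_n\gamma_n=\varnothing$. Take $z_n\in P$ equal
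to $K$ on $\N\times E_n$ and to $\gamma_n^{-1}K'$ on $\N\times E_n\gamma_n$. Then
$(rz_n)$ has type $(K,K')$.

The sequences $[K_n,L_n]_\tau$ have type $(K,K')$, uniformly in $\tau$. So for
large $n$ all the sets on this path miss the boundary of $U\cap\gamma_n^{-1}V$.
Meeting that open set is therefore an open and closed condition on $\tau$.
\end{proof}

\begin{theorem}\label{hyper}
If $\cK_F(X)$ has more than one point, the following assertions are equivalent:
\begin{itemize}
\item[\rm(i)] $\cK_F(X)$ is conjugate to $Q^\Gamma$;
\item[\rm(ii)] $\cK_F(X)$ is injective;
\item[\rm(iii)] $F\ne\varnothing$, the space $Y:=X\setminus F$ is locally
connected, $\Gamma$ acts properly on $Y$, and $Y/\Gamma$ has no compact
component.
\end{itemize}
\end{theorem}

\begin{proof}
(i) $\Rightarrow$ (ii) is clear.

\smallskip
\noindent(ii) $\Rightarrow$ (iii): Suppose $F=\varnothing$, and take $x\ne x'$ in
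$X$. For $a,b\in\{x,x'\}$ let $(K_n^{ab})$ have type $(\{a\},\{b\})$. The
sequences $K_n^{xx}\cup K_n^{x'x'}$ and $K_n^{xx'}\cup K_n^{x'x}$ have the same
type. If $U$ is a small neighborhood of $x$, the first eventually meets
$U\cap\gamma_n^{-1}U$ and the second does not. This contradicts
Lemma~\ref{cross}.

Suppose the action on $Y$ is not proper. Then there are distinct $\gamma_n$ and
points $y_n\to y\in Y$ with $\gamma_ny_n\to y'\in Y$. Let $L_n$ be the union of
sequences of types $(F\cup\{y\},F)$ and $(F,F\cup\{y'\})$. It has the same type
as $F\cup\{y_n\}$. Small neighborhoods $U\ni y$ and $V\ni y'$ again contradict
Lemma~\ref{cross}.

Let $U$ be an open neighborhood of a point $y$ with $\ov U\subset Y$. Being a
retract of $P$, the space $\cK_F(X)$ is locally connected. So $F\cup\{y\}$ has a
connected neighborhood consisting of sets $K$ which meet $U$ and miss
$\partial U$. The compact sets $K\cap U$ form a connected family containing
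$\{y\}$. Their union is thus a connected neighborhood of $y$ inside $U$. Hence
$Y$ is locally connected.

Finally, the path $[F,X]_\tau$ consists of invariant sets. If $Y/\Gamma$ had a
compact component, which is necessarily open, then meeting its preimage would be
an open and closed condition along this path. But $X$ meets it and $F$ does not.

\smallskip
\noindent(iii) $\Rightarrow$ (i): Identify $\cK_F(X)$ with the space $\cK$ of
closed subsets containing $\infty$ of the one-point compactification $Y^+$. We
check the two conditions in Theorem~\ref{main}(a).

The action on $Y$ is free and proper, so $Y\to Y/\Gamma$ is a covering. Neither
space has a compact component, so their one-point compactifications are connected.
By Theorem~0(a) they are Peano continua. By Theorem~0(c), the space $\cK$ is an
absolute retract, being a retract of the space $\cK(Y^+)$.

Cover $Y/\Gamma$ by the interiors of a locally finite sequence of Peano continua,
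each inside an evenly covered open set. Join them to $\infty$ by arcs whose
diameters tend to $0$. Lifting each continuum together with its arc, we obtain
Peano continua $D_i\subset Y^+$ containing $\infty$ such that the family
$(\gamma D_i)_{\gamma,i}$ is locally finite in $Y$. Give $D_i$ a geodesic metric
$d_i$, with closed balls $B_i(\cdot,\cdot)$. Choose continuous functions
$\psi_i:Y\to I$ with compact supports in $D_i$, such that the translates of the
sets $\{\psi_i=1\}$ cover $Y$. Put $S_i:=\supp\psi_i\cup\{\infty\}$ and
$\psi_i(\infty):=1$.

\emph{Injectivity.} Let $Z$ be a nonempty closed invariant subset of a system
$M$, and let $f:Z\to\cK$ be a morphism. Extend $f$ to a continuous, not
necessarily equivariant, map $E:M\to\cK$. For $w\in M$, consider the points
$x\in Y$ such that
$$
\psi_i(x)=1\quad\text{and}\quad
\gamma^{-1}x\in E(\gamma^{-1}w)\cap\supp\psi_j\ \text{ for some }\gamma,j .
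$$
Let $e_i(w)$ be the supremum of their $d_i$-distances to the nonempty set
$\{y\in E(w)\cap S_i:\psi_i(y)\ge1/2\}$, with $\sup\varnothing=0$. For a given
$i$ only finitely many $\gamma$ can occur, and $\gamma E(\gamma^{-1}w)=E(w)$ on
$Z$. So the bounded function $e_i$ tends to $0$ as $w$ approaches $Z$. Choose a
continuous function $c_i$ on $M$ which vanishes on $Z$ and exceeds $2e_i$ off
$Z$. Define
$$
E_i(w):=\bigcup_{y\in E(w)\cap S_i}B_i\big(y,c_i(w)\psi_i(y)\big),\qquad
\tilde f(w):=\bigcup_{\gamma,i}\gamma^{-1}E_i(\gamma w).
$$
Each $E_i$ has closed graph. By local finiteness, $\tilde f$ takes values in
$\cK$ and is upper semicontinuous. It is equivariant and equals $f$ on $Z$.

We check lower semicontinuity. Let $w\in Z$ and $x\in f(w)\cap Y$. After
translating, we may assume $\psi_i(x)=1$ for some $i$. For $w'$ near $w$, the set
$E(w')$ has points near $x$, and they belong to $E_i(w')$.

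Now let $w\notin Z$. Call $x\in D_i$ \emph{stable} for $(i,w)$ if
$d_i(x,y)<c_i(w)\psi_i(y)$ for some $y\in E(w)\cap S_i$. Such a point lies in
$E_i(w')$ for all $w'$ near $w$. Since the metrics are geodesic, a point
$x\in E_j(w)$ is either a limit of stable points or belongs to
$E(w)\cap\supp\psi_j$. In the second case, choose $\gamma$ and $i$ with
$\psi_i(\gamma x)=1$. The inequality $c_i(\gamma w)>2e_i(\gamma w)$ shows that
$\gamma x$ is stable for $(i,\gamma w)$. In both cases $x$ lies in the lower
limit of $\tilde f(w')$ as $w'\to w$. By equivariance the same holds for every
point of $\tilde f(w)$. Hence $\tilde f$ is continuous.

\emph{Disjoint faces.} Given a compact set $C\subset Y$, let $N\subset Y$ be the
preimage of the complement of a relatively compact open subset of $Y/\Gamma$
containing the image of $C$. Then $N$ is closed in $Y$, invariant, disjoint from
$C$, and has nonempty interior $N^\circ$. Take a nonempty open set $V$ whose
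closure is a compact subset of $N^\circ$ with pairwise disjoint translates. Take
a path $\alpha:I\to\ov V$ with $\alpha(0)\in\partial V$ and $\alpha(1)\in V$.
Define
$$
u(K,t):=(K\setminus N^\circ)\cup(N\setminus\Gamma V)\cup
\{\gamma^{-1}\alpha(t(\gamma)):\gamma\in\Gamma\}.
$$
This is a morphism $\cK\times I^\Gamma\to\cK$; it is continuous in $K$ because
$N\setminus N^\circ\subset N\setminus\Gamma V$. The sets $u(K,t)$ and $K$ agree
on $C$ and both contain $\infty$. So $u$ is close to the projection when $C$ is
large. Finally, $u(K,t)$ meets $V$ if $t(e)=1$ and misses $V$ if $t(e)=0$.
\end{proof}

For a nonzero translation of $\R^n$, extended to $X=\R^n\cup\{\infty\}$, and
$F=\{\infty\}$, the orbit space is $\R^{n-1}\times S^1$. This gives the example
in the Introduction.

\end{document}
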